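\documentclass[reqno]{amsart}
\usepackage[paper=letterpaper,margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\idc}{\mathbf{1}}
\newcommand{\ep}{\epsilon}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\tom}{\widetilde{\omega}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cond}[theorem]{Condition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[KPZ upper bound without integrability]{KPZ upper bound for first passage percolation and non-integrable higher spin vertex models}
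\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study first passage percolation on $\ZZ^d$, $d\ge2$, with general bounded weights, and a family of stochastic higher spin vertex models for which no exact solution is known. For almost every slope of the target hyperplane, we prove that the point-to-plane passage time fluctuates by at most $n^{1/3}$ and its geodesics by at most $n^{2/3}$. No hypothesis on the limit shape is needed. We also prove that the planar limit shape is differentiable. The main input is that the transversal increments of the passage time are dominated, in the convex order, by a simple random walk.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{KPZ exponents and KPZ scaling theory}
A random interface in the Kardar--Parisi--Zhang (KPZ) class \cite{KPZ86} is expected to fluctuate at time $n$ on the scale $n^{\chi}$, with correlation length $n^{\xi}$. In the plane, the values $\chi=1/3$ and $\xi=2/3$ are predicted by two relations \cite{HHF85},
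\begin{equation}\label{eq:relations}
2\xi=1+\chi,\qquad 2\chi=\xi .
\end{equation}
The first expresses the curvature of the limit shape. The second expresses the belief that the interface looks like a random walk in space. The KPZ scaling theory \cite{KMH92} further predicts that the fluctuation has size $(A^2|\Lambda''|n)^{1/3}$, where $A$ is the diffusivity of this walk and $\Lambda$ is the growth speed as a function of the slope.

These predictions are well understood for integrable models. For the stochastic higher spin six vertex model of \cite{CP16}, Lin \cite{Lin20} proved convergence to the KPZ equation under weak asymmetry and matched its coefficients with the scaling theory. Stationary fluctuations of order $n^{1/3}$ were obtained in \cite{IMS20}, and the full scaling limit of the stochastic six vertex model in \cite{ACH24}. In these models the second relation in \eqref{eq:relations} is visible from an explicit product stationary measure. Such a measure is generally lost when the weights are perturbed.

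Much less is known without this structure, and the basic test case is first passage percolation (FPP); see \cite{ADH17}. Kesten \cite{Kes93} bounded the variance of the passage time by $Cn$. This was improved to $Cn/\log n$ in \cite{BKS03,BR08,DHS15}. Alexander \cite{Ale97} showed that the mean is within $Cn^{1/2}\log n$ of its first order approximation. Newman and Piza \cite{NP95} proved $\xi\le3/4$ in directions of curvature, and Chatterjee \cite{Cha13} proved the first relation in \eqref{eq:relations} assuming that the exponents exist. A polynomial improvement of the variance bound has been obtained for rotationally invariant continuum models \cite{BSS}. To our knowledge, on the lattice no bound $n^{1-\ep}$ was known for general weights, in any direction.

In this paper we prove the inequality $2\chi\le\xi$ in every dimension, without any knowledge of stationary measures. We deduce $\chi\le1/3$ and $\xi\le2/3$ for almost every slope, with the dependence on $\Lambda''$ that the scaling theory predicts.

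\subsection{The model}
Fix $d\ge2$ and a set of steps $\mathcal S\subset\{-1,0,1\}^d\setminus\{0\}$ which contains $\pm e_1,\dots,\pm e_d$. The edges are the pairs $(x,x+e)$ with $x\in\ZZ^d$ and $e\in\mathcal S$. Either all these edges are distinct, or $\mathcal S=-\mathcal S$ and opposite edges are identified. The edges carry independent weights $\omega\in[0,1]$, whose joint law is translation invariant. The \emph{passage time} $T(x,z)$ is the infimum of the total weight of the paths from $x$ to $z$. The following will be in force throughout.

\begin{cond}\label{cond:1}
There is a convex, positively homogeneous function $g$ on $\RR^d$, positive away from $0$, such that $\EE T(0,z)=g(z)+o(|z|)$. For each $\ep>0$ there are $C,c>0$ such that
\[
\PP\big(T(0,z)\le(1-\ep)g(z)\big)\le Ce^{-c|z|},\qquad z\in\ZZ^d .
\]
\end{cond}

The set $\{g\le1\}$ is the \emph{limit shape}. We have two examples in mind.

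\begin{defin}[standard FPP]\label{def:fpp}
The weights are i.i.d.\ on the undirected nearest neighbor edges of $\ZZ^d$, and $\PP(\omega=0)<p_c$, the critical probability of bond percolation.
\end{defin}

It is classical that standard FPP satisfies Condition \ref{cond:1} \cite{Kes86,Tal95,Ahl15}. The bound $\omega\le1$ is only a normalization of bounded weights.

\begin{defin}[max-plus higher spin vertex model]\label{def:vertex}
Fix $I\in\ZZ_{\ge1}$, and let $w_{x,y}$ be i.i.d.\ with an \textbf{arbitrary} law on $\{0,\dots,I\}$. The vertex $(x,y)\in\ZZ_{\ge1}^2$ receives $i_1$ lines from the south and $j_1$ lines from the west. With $m=\max(i_1,I-j_1,w_{x,y})$, it sends $i_2=m-I+j_1$ lines to the north and $j_2=I+i_1-m$ lines to the east. In each row $I$ lines enter from the left, and no line enters from the bottom. The height $h(x,y)$ is the number of lines leaving the vertices $(1,y),\dots,(x,y)$ to the north.
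\end{defin}

Lines are conserved and every edge carries at most $I$ of them. For $I=1$ this is the totally asymmetric stochastic six vertex model. For $I\ge2$ and a general law of $w$, we know of no Yang--Baxter equation and no explicit stationary measure. Appendix \ref{app:vertex} shows that $h$ is an affine function of a passage time which satisfies Condition \ref{cond:1}.

We write points as $(m,y)\in\ZZ\times\ZZ^{d-1}$ and call $m$ the \emph{level}. The slopes range over the nonempty open convex set
\[
\Theta=\big\{\theta\in\RR^{d-1}:\ip{\theta}{y}<g(0,y)\text{ for all }y\in\RR^{d-1}\setminus\{0\}\big\}.
\]
For $\theta\in\Theta$ and $n\in\ZZ_{\ge0}$, the \emph{point-to-plane passage time} and its speed are
\begin{equation}\label{eq:H}
H_n^\theta(x)=\min_{y\in\ZZ^{d-1}}\big[T(x,x+(n,y))-\ip{\theta}{y}\big],\qquad
\Lambda(\theta)=\min_{v\in\RR^{d-1}}\big[g(1,v)-\ip{\theta}{v}\big].
\end{equation}
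Up to sign, $y\mapsto H_n^\theta((0,y))$ is the interface grown for time $n$ from flat initial data of slope $\theta$, measured from its initial position. We write $H_n^\theta=H_n^\theta(0)$, and call a path attaining this minimum a \emph{geodesic}. The function $\Lambda$ is concave. By Alexandrov's theorem, it is twice differentiable (it has a second order Taylor expansion) at almost every $\theta\in\Theta$.

\subsection{Result}
Given $v\in\RR^{d-1}$ and $1\le m\le n$, let $R_{m,n}$ be the largest value of $|y-mv|$ such that $(m,y)$ lies on a geodesic for $H^\theta_n$. Here $|\cdot|$ is the sup norm. Our main theorem is the following.

\begin{theorem}\label{thm:main}
There is a constant $C$, depending only on $d$, with the following property. Suppose that $\Lambda$ is twice differentiable at $\theta\in\Theta$. Let $v=-\nabla\Lambda(\theta)$ and $\kappa>\sup_{|\eta|\le1}|\ip{\eta}{\nabla^2\Lambda(\theta)\eta}|$. Then for all large $n$ and all $p\ge2$,
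\[
\norm{H_n^\theta-n\Lambda(\theta)}_p\le Cp\,(\kappa n)^{1/3},\qquad
\max_{1\le m\le n}\norm{R_{m,n}}_p\le Cp\,(\kappa n)^{2/3}.
\]
In particular, $\var\,H_n^\theta=O(n^{2/3})$ for almost every $\theta\in\Theta$.
\end{theorem}

Since the bounds are linear in $p$, both quantities have exponential tails on their KPZ scales. The theorem rests on the next one, which holds for \emph{every} slope and every $n$. Let $S_k$ denote the simple random walk on $\ZZ$.

\begin{theorem}\label{thm:walk}
Let $\theta\in\Theta$, $n\ge0$, $y\in\ZZ^{d-1}$ and $\Delta_y=H_n^\theta((0,y))-H_n^\theta(0)$. For every convex function $\varphi$ and every $\lambda\in\RR$,
\[
\EE\varphi(\Delta_y)\le\EE\varphi\big(6S_{|y|_1}\big),\qquad \EE\Delta_y^2\le18|y|_1,\qquad \EE e^{\lambda\Delta_y}\le e^{9\lambda^2|y|_1}.
\]
\end{theorem}

Where the curvature is non-degenerate, we also control the point-to-point passage time.

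\begin{theorem}\label{thm:p2p}
In the setting of Theorem \ref{thm:main}, suppose that $\nabla^2\Lambda(\theta)$ is invertible, and let $z_n=(n,\floor{nv})$. Then for every $p\ge2$,
\[
\norm{T(0,z_n)-g(z_n)}_p=O\big(n^{1/3}\log^2n\big).
\]
\end{theorem}

\begin{cor}\label{cor:vertex}
For the vertex model of Definition \ref{def:vertex}, with any spin and any law of $w$,
\[
\var\Big[\max_{y\ge0}\big(h(n,y)-\varrho y\big)\Big]=O(n^{2/3})\qquad\text{for almost every }\varrho\in(0,I).
\]
\end{cor}

Our estimates also give regularity of the limit shape. A \emph{corner} is a boundary point whose normal cone has nonempty interior.

\begin{theorem}\label{thm:shape}
Consider standard FPP, and suppose that the atom of $\omega$ at its essential infimum has mass less than $p_c$ (for instance, that the law is continuous). Then the limit shape has no corner, so it is not a polytope. If $d=2$, its boundary is of class $C^{1,\alpha}$ for every $\alpha<1/2$.
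\end{theorem}

Earlier work established differentiability at the edge of the percolation cone \cite{AD13}, and produced special weight distributions whose limit shapes are not polygons \cite{DH13} or have many sides \cite{DEP24}. For continuum models, differentiability was proved in \cite{BD24} using shear transformations, which are not available on the lattice.

Unbounded weights, such as the exponential weights of the Eden model, cost only a logarithm.

\begin{cor}\label{cor:unbounded}
Consider standard FPP, with the assumption $\omega\le1$ replaced by $\EE e^{c\omega}<\infty$ for some $c>0$. Then $\var\,H_n^\theta=O\big(n^{2/3}(\log n)^{8/3}\big)$ whenever $\Lambda$ is twice differentiable at $\theta\in\Theta$, and Theorem \ref{thm:shape} remains true.
\end{cor}

\begin{remark}
The exponent $1/3$ cannot be lowered within our class of models, since it is attained by Definition \ref{def:vertex} with $I=1$ \cite{Joh00,MN05}. We do not prove a matching lower bound for general weights in $d=2$, and smaller exponents are expected for $d\ge3$. We cannot exclude that a given slope, such as $\theta=0$, belongs to the exceptional null set in Theorem \ref{thm:main}. The invertibility in Theorem \ref{thm:p2p} is a hypothesis that we do not verify. It is used nowhere else.
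\end{remark}

\subsection{Method}
For stationary integrable models, the variance equals a multiple of the expected exit point of the geodesic, and the exponents follow by comparing nearby slopes \cite{CG06,BCS06}. We keep this outline, and we use curvature as in \cite{NP95}. The new ingredient is a substitute for the variance identity.

The law of $\Delta_y$ is determined by the function
\[
u\longmapsto\EE\min\big(u+H_n^\theta(0),\,H_n^\theta((0,y))\big).
\]
The minimum is a \emph{single} passage time with two competing sources, as in the two-type growth of \cite{HP98}. We ask how its mean changes when the second source moves by a unit vector $b$. To answer this, we grow the two clusters for $k$ steps, displace the second one by $b$, and complete both in a fresh environment. For $k=0$ we see sources at distance $y+b$. For $k=\infty$ we see sources at distance $y$, because the target is invariant under the displacement. We compare consecutive values of $k$, in the manner of Lindeberg.

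One step has two effects. First, weights which the displaced clusters would have shared become independent. By the Harris inequality this has a favorable sign. Second, one type takes a vertex which the other type wanted to use. We charge this loss to the increase of the best passage time of the blocked type in the \emph{undisplaced} system. These increases telescope, and they stop counting once the blocked type trails by more than $3$. Hence the total cost is at most $(3-|\Delta_y-u|)_+$, which is no more than the cost of one step of a random walk.

The cost also vanishes unless the two sources have a common nearly optimal endpoint. Summing over $y$, we bound the variance by the transversal scale, that is, $2\chi\le\xi$. For the KPZ equation, the observation that spatial fluctuations are produced only where two polymers meet appears in the Gaussian integration by parts of \cite{GQ24}. That computation motivated the argument above.

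\subsection{Outline}
Section \ref{sec:prelim} collects a priori bounds. Section \ref{sec:explore} constructs the two-type exploration and proves its deterministic properties. Section \ref{sec:displace} contains the key inequality and the proof of Theorem \ref{thm:walk}. Theorems \ref{thm:main}, \ref{thm:p2p} and \ref{thm:shape} are proved in Sections \ref{sec:main}, \ref{sec:p2p} and \ref{sec:shape}. The two corollaries are proved in the appendices.

\subsection{Notation}
We write $\norm{X}_p=(\EE|X|^p)^{1/p}$ and $s\wedge t=\min(s,t)$. The $\ell^1$ norm is $|\cdot|_1$, and $\floor{\cdot}$ acts coordinatewise. A \emph{transversal unit vector} is one of $\pm e_2,\dots,\pm e_d$; we also regard it as an element of $\ZZ^{d-1}$. For an environment $\zeta$, that is, a family of edge weights in $[0,1]$, the shifted environment is $(\tau_b\zeta)(e)=\zeta(e+b)$. Constants $C,c$ may change from line to line. We omit the superscript $\theta$ when it is fixed.

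\section{The point-to-plane passage time}\label{sec:prelim}
Since $\omega\le1$, we have $g(z)\le|z|_1$, and hence $|\theta|<1$ for $\theta\in\Theta$. For $\ep\in(0,1)$ set
\[
\Xi_\ep(x)=\sup_{z\in\ZZ^d}\big[(1-\ep)g(z)-T(x,x+z)\big]\ge0 .
\]
The event $\Xi_\ep(x)>t$ can only be caused by some $z$ with $|z|_1>t$. So $\Xi_\ep(x)$ has an exponential tail, by Condition \ref{cond:1}. If $\Theta'\subset\Theta$ is compact, then for all small $\ep$,
\begin{equation}\label{eq:coercive}
(1-\ep)g(m,y)-\ip{\theta}{y}\ge c|y|-|m|,\qquad\theta\in\Theta',\ (m,y)\in\RR^d .
\end{equation}
In particular, almost surely only finitely many self-avoiding paths from a given point to a given level have tilted weight below a given number. Thus geodesics exist.

\begin{lemma}\label{lem:apriori}
Let $\Theta'\subset\Theta$ be compact and $\theta\in\Theta'$. Then $\norm{H_n}_p\le C(\Theta')(n+p)$ and $\EE H_n/n\to\Lambda(\theta)$. For a transversal unit vector $b$ we have $|H_n(x+b)-H_n(x)|\le2$. For $m,N\ge0$,
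\begin{equation}\label{eq:compose}
H_{m+N}=\min_y\big[T(0,(m,y))-\ip{\theta}{y}+H_N((m,y))\big].
\end{equation}
\end{lemma}
\begin{proof}
For every $v$,
\[
n\min_{v'}\big[(1-\ep)g(1,v')-\ip{\theta}{v'}\big]-\Xi_\ep(0)\le H_n\le T(0,(n,\floor{nv}))-\ip{\theta}{\floor{nv}}.
\]
Taking $v=0$ gives the moment bound. By \eqref{eq:coercive}, the minimum on the left tends to $\Lambda(\theta)$ as $\ep\downarrow0$, and choosing $v$ optimal in \eqref{eq:H} gives the limit. Moving the source by $b$ changes each passage time by at most $1$, and changes the linear term by at most $1$. Finally, \eqref{eq:compose} holds because every path from level $0$ to level $m+N$ visits level $m$.
\end{proof}

\section{The two-type exploration}\label{sec:explore}
Fix $n\ge0$, $\theta\in\Theta$, $y\in\ZZ^{d-1}$ and $u\in\RR$. Let $\Pi=\{n\}\times\ZZ^{d-1}$, and define the terminal cost $\psi(n,y')=-\ip{\theta}{y'}$. We run Dijkstra's algorithm from two sources and keep a separate label for each of them.

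\begin{defin}\label{def:state}
A state $\sigma$ consists of a finite set $E\subset\ZZ^d$ of explored vertices, each of type $1$ or $2$, and two label functions $\ell_1,\ell_2:\ZZ^d\to\RR\cup\{\infty\}$. In the initial state, $E=\emptyset$, $\ell_1(0)=u$, $\ell_2((0,y))=\ip{\theta}{y}$, and all other labels are $\infty$.

To update $\sigma$, choose $a\notin E$ and $i\in\{1,2\}$ minimizing $\ell_i(a)$, breaking ties by a fixed rule. Let $\mathcal E$ be the set of edges from $a$ to the other vertices outside $E$. Given weights $q\in[0,1]^{\mathcal E}$, the new state $\sigma[q]$ is obtained by adding $a$ to $E$ with type $i$, and replacing $\ell_i(x)$ by $\ell_i(x)\wedge(\ell_i(a)+q(a,x))$ for each $(a,x)\in\mathcal E$.
\end{defin}

We only consider states reached from the initial one by finitely many updates. Let $t(\sigma)$ be the smallest label, of either type, outside $E$. This number does not decrease under an update. Hence for every $x\in E$ of type $i$,
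\begin{equation}\label{eq:labels}
\ell_i(x)\le t(\sigma),\qquad \ell_i(x+e)\le t(\sigma)+1\quad\text{if }e\in\mathcal S\text{ and }x+e\notin E .
\end{equation}

A path $\pi=(x_0,\dots,x_m)$ is \emph{admissible} for $\sigma$ if $x_m\in\Pi$, and either $m=0$ or no vertex of $\pi$ lies in $E$. Its \emph{$i$-value} in an environment $\zeta$ is $\ell_i(x_0)+\zeta(\pi)+\psi(x_m)$. Let $V_i(\sigma,\zeta)$ be the infimum of the $i$-values of admissible paths, and put $V=V_1\wedge V_2$. These quantities are nondecreasing in $\zeta$, and they depend on $\zeta$ only through the edges with both endpoints outside $E$.

\begin{lemma}\label{lem:update}
Let $a,i,\mathcal E$ be as in the update of $\sigma$, let $j=3-i$, and let $\sigma'=\sigma[\zeta|_{\mathcal E}]$. Then
\[
V_i(\sigma',\zeta)=V_i(\sigma,\zeta),\qquad V_j(\sigma',\zeta)\ge V_j(\sigma,\zeta),\qquad V(\sigma',\zeta)=V(\sigma,\zeta).
\]
Moreover, $V_j(\sigma[q],\zeta)$ does not depend on $q$. The function $q\mapsto V_i(\sigma[q],\zeta)$ is nondecreasing and varies by at most $1$.
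\end{lemma}
\begin{proof}
A path which is admissible for $\sigma'$ is admissible for $\sigma$, with the same $j$-value. If the update has lowered its $i$-value, then the same $i$-value is achieved in $\sigma$ by prepending $a$. So neither $V_i$ nor $V_j$ decreases.

Suppose that $\pi$ is admissible for $\sigma$ but not for $\sigma'$. Then $\pi$ visits $a$, and both labels of its first vertex are at least $\ell_i(a)$. If $\pi$ ends at $a$, replace it by the one-vertex path $(a)$. Otherwise, replace it by its part strictly after the last visit to $a$. The new path is admissible for $\sigma'$ and has the same endpoint. Its $i$-value in $\sigma'$ is at most both the $i$-value and the $j$-value of $\pi$ in $\sigma$. Hence $V_i$ and $V$ do not increase. The last two assertions follow directly from the update rule.
\end{proof}

The next lemma says that little is lost when one of the two types uses a shifted environment.

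\begin{lemma}\label{lem:shift}
For every state $\sigma$, environment $\zeta$, transversal unit vector $b$ and $\{i,j\}=\{1,2\}$,
\[
V_i(\sigma,\tau_{-b}\zeta)\wedge V_j(\sigma,\zeta)\le V(\sigma,\zeta)+2 .
\]
\end{lemma}
\begin{proof}
Let $\pi=(x_0,\dots,x_m)$ be admissible, with $i$-value $s$ in $\zeta$. It suffices to show that the left side is at most $s+2$. This is clear if $m=0$, since the value then does not involve the environment.

Let $m\ge1$, so that $\pi$ avoids $E$ and $\ell_i(x_0)\ge t(\sigma)$. The edges of $\pi+b$ have the same weights in $\tau_{-b}\zeta$ as the edges of $\pi$ have in $\zeta$. Also, $\psi(x_m+b)\le\psi(x_m)+1$. If $\pi+b$ avoids $E$, the path $(x_0,x_0+b,\dots,x_m+b)$ is admissible, and its $i$-value in $\tau_{-b}\zeta$ is at most $s+2$.

Otherwise, let $r$ be the last index with $x_r+b\in E$. We apply \eqref{eq:labels} to this vertex.
\begin{itemize}
\item If $x_r+b$ has type $i$ and $r=m$, the one-vertex path $(x_m+b)$ has $i$-value at most $s+1$.
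\item If $x_r+b$ has type $i$ and $r<m$, then $\ell_i(x_{r+1}+b)\le t(\sigma)+1$. The admissible path $(x_{r+1}+b,\dots,x_m+b)$ has $i$-value at most $s+2$ in $\tau_{-b}\zeta$.
\item If $x_r+b$ has type $j$, then $\ell_j(x_r)\le t(\sigma)+1$, because $-b\in\mathcal S$. The admissible path $(x_r,\dots,x_m)$ has $j$-value at most $s+1$ in $\zeta$.\qedhere
\end{itemize}
\end{proof}

\section{The displacement inequality and proof of Theorem \ref{thm:walk}}\label{sec:displace}
For $y\in\ZZ^{d-1}$, define the set of nearly optimal endpoints and the \emph{contact event}
\[
\mathcal A_y=\big\{z\in\Pi:\ \ip{\theta}{y}+T((0,y),z)+\psi(z)\le H_n((0,y))+3\big\},\qquad
\mathcal C_y=\{\mathcal A_0\cap\mathcal A_y\ne\emptyset\}.
\]
Everything in the paper is derived from the following inequality.

\begin{prop}\label{prop:displace}
For every $y\in\ZZ^{d-1}$, transversal unit vector $b$ and $u\in\RR$,
\[
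\EE(\Delta_{y+b}-u)_+-\EE(\Delta_y-u)_+\le\EE\big[(3-|\Delta_y-u|)_+\idc_{\mathcal C_y}\big].
\]
\end{prop}
\begin{proof}
Let $\sigma_0,\sigma_1,\dots$ be the states obtained by updating with the weights of $\omega$, and let $\mathcal F_k$ be generated by the weights used in the first $k$ updates. Each of these edges has an endpoint in the explored set $E_k$. So given $\mathcal F_k$, the weights of the edges with both endpoints outside $E_k$ still have their original law.

Every finite label is the initial label of a source plus the weight of a path from that source. Hence only finitely many vertices ever receive a label below a given number. It follows that every vertex with a finite label is eventually explored, and so $E_k\uparrow\ZZ^d$.

\medskip
\noindent\textbf{Step 1: the undisplaced system.} Put $X^i_k=V_i(\sigma_k,\omega)$. Then $X_0^1=u+H_n(0)$ and $X_0^2=H_n((0,y))$. By Lemma \ref{lem:update}, both sequences are nondecreasing, and $X^1_k\wedge X^2_k$ equals $X:=X_0^1\wedge X_0^2$ for all $k$. Define
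\[
D_k=\sum_{i=1}^2\Big[X^i_{k+1}\wedge(X+3)-X^i_k\wedge(X+3)\Big]\ge0 .
\]
We claim that
\begin{equation}\label{eq:telescope}
\sum_{k\ge0}D_k\le(3-|\Delta_y-u|)_+\idc_{\mathcal C_y}.
\end{equation}
One of the two sequences, say $X^i$, is constantly equal to $X$. The other one, $X^j$, starts at $X+|\Delta_y-u|$. So the sum telescopes to at most $(3-|\Delta_y-u|)_+$.

Suppose that the sum is positive. Then $X_0^j<X+3$, and there is a first $k$ with $X^j_{k+1}>X^j_k=X^j_0$. A path attaining $X^j_k$ is not admissible for $\sigma_{k+1}$, and the vertex explored in this step has type $i$. Let $z$ be the endpoint of this path. It is an optimal endpoint for source $j$. By the proof of Lemma \ref{lem:update}, some path ending at $z$ has $i$-value at most $X^j_0<X^i_0+3$. Thus $z\in\mathcal A_0\cap\mathcal A_y$, which proves \eqref{eq:telescope}.

\medskip
\noindent\textbf{Step 2: the interpolation.} Let $\tom$ be an independent copy of $\omega$, and set
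\[
Y_k=V_1(\sigma_k,\tom)\wedge V_2(\sigma_k,\tau_b\tom).
\]
Then $Y_0$ has the law of $(u+H_n(0))\wedge H_n((0,y+b))$. Let us show that $Y_k$ is integrable and that
\begin{equation}\label{eq:limit}
\liminf_{k\to\infty}\EE Y_k\ge\EE X .
\end{equation}
By Lemma \ref{lem:shift}, $Y_k\le V(\sigma_k,\tau_b\tom)+2$, and the right side has the law of $X+2$. For a lower bound, note that one-vertex paths have value at least $X$. Any other admissible path runs from some $x\notin E_k$ to some $z\in\Pi$. Take $\ep$ as in \eqref{eq:coercive}, and let $\widetilde\Xi(x)$ be the larger of the two values of $\Xi_{\ep/2}(x)$ in the environments $\tom$ and $\tau_b\tom$. The value of such a path is at least
\[
(1-\tfrac\ep2)\big(g(x)+g(z-x)\big)+\psi(z)-\Xi_{\ep/2}(0)-\widetilde\Xi(x)-C
\ \ge\ \tfrac\ep2g(x)-\Xi_{\ep/2}(0)-\widetilde\Xi(x)-C-n,
\]
where $C$ depends on $u$ and $y$. By a union bound, $\sup_x[\widetilde\Xi(x)-\frac\ep4g(x)]$ is integrable. Hence
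\[
Y_k\ge X\wedge\Big(\tfrac\ep4\min_{x\notin E_k}g(x)-Z\Big)
\]
for an integrable $Z$ which does not depend on $k$. Since $E_k\uparrow\ZZ^d$, monotone convergence gives \eqref{eq:limit}.

\medskip
\noindent\textbf{Step 3: one step of the interpolation.} We claim that
\begin{equation}\label{eq:onestep}
\EE[Y_{k+1}\mid\mathcal F_k]\le\EE[Y_k\mid\mathcal F_k]+\EE[D_k\mid\mathcal F_k].
\end{equation}
In this step all expectations are conditional on $\mathcal F_k$. This determines $\sigma=\sigma_k$, together with the vertex $a$, the type $i$ and the edge set $\mathcal E$ of the next update. Let $j=3-i$. Denote by $\zeta$ the environment used by type $j$ in $Y_k$, and by $\zeta'$ the one used by type $i$. Both have the law of $\omega$, and $\zeta'=\tau_{\pm b}\zeta$. Define
\[
\alpha(q)=V_i(\sigma[q],\zeta'),\qquad\beta=V_j(\sigma,\zeta),\qquad\beta'=V_j(\sigma[q],\zeta)\ge\beta,
\]
and recall that $\beta'$ does not depend on $q$. Put $q'=\zeta'|_{\mathcal E}$. By Lemma \ref{lem:update},
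\[
Y_k=\alpha(q')\wedge\beta,\qquad Y_{k+1}=\alpha(\omega|_{\mathcal E})\wedge\beta',
\]
where $\omega|_{\mathcal E}$ has the law of $q'$ and is independent of $\zeta'$.

Condition further on the weights of $\zeta'$ outside $\mathcal E$. This determines the function $\alpha$, because $a$ is explored in $\sigma[q]$. Both $\alpha(q')$ and $\beta'$ are nondecreasing functions of the independent coordinates of $q'$. The Harris inequality gives
\[
\PP\big(\alpha(q')>s,\ \beta'>s\big)\ge\PP\big(\alpha(q')>s\big)\,\PP(\beta'>s)=\PP(Y_{k+1}>s),\qquad s\in\RR .
\]
Averaging over the extra conditioning, we obtain
\begin{equation}\label{eq:harris}
\EE Y_{k+1}-\EE Y_k\le\EE\big[\alpha(q')\wedge\beta'-\alpha(q')\wedge\beta\big].
\end{equation}

Next apply Lemma \ref{lem:shift} to the state $\sigma[\zeta|_{\mathcal E}]$. Together with Lemma \ref{lem:update}, it gives
\[
\alpha(q')\wedge\beta'\le\big(\alpha(\zeta|_{\mathcal E})\wedge\beta'\big)+1\le V\big(\sigma[\zeta|_{\mathcal E}],\zeta\big)+3=V(\sigma,\zeta)+3=:M .
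\]
The integrand on the right of \eqref{eq:harris} is the length of $[\beta,\beta']\cap(-\infty,\alpha(q')]$. We have just shown that this set lies in $(-\infty,M]$. So the integrand is at most $\beta'\wedge M-\beta\wedge M$. This last quantity is a function of the weights of $\zeta$ on the edges with both endpoints outside $E_k$. Its conditional law is therefore unchanged if we replace $\zeta$ by $\omega$, and it then becomes $D_k$. This proves \eqref{eq:onestep}.

\medskip
Summing \eqref{eq:onestep} and using \eqref{eq:telescope} and \eqref{eq:limit}, we get
\[
\EE X-\EE Y_0\le\EE\big[(3-|\Delta_y-u|)_+\idc_{\mathcal C_y}\big].
\]
Finally, $X=H_n((0,y))-(\Delta_y-u)_+$, and $Y_0$ has the law of the same expression with $y+b$ in place of $y$. Since $\EE H_n((0,y))$ does not depend on $y$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:walk}]
The variables $\Delta_y$ and $\Delta_{y+b}$ are bounded and centered. Integrating Proposition \ref{prop:displace} against the measure $\varphi''(du)$ therefore gives, for convex $\varphi$,
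\begin{equation}\label{eq:convex}
\EE\varphi(\Delta_{y+b})-\EE\varphi(\Delta_y)\le\EE\Big[\big(\varphi(\Delta_y+3)+\varphi(\Delta_y-3)-2\varphi(\Delta_y)\big)\idc_{\mathcal C_y}\Big].
\end{equation}
By convexity this implies $\EE\varphi(\Delta_{y+b})\le\frac12\EE[\varphi(\Delta_y+6)+\varphi(\Delta_y-6)]$, and the first assertion follows by induction on $|y|_1$. For the other two, take $\varphi(s)=s^2$ and $\varphi(s)=e^{\lambda s}$ in \eqref{eq:convex}, and use $2\cosh(3\lambda)-1\le\cosh^2(3\lambda)\le e^{9\lambda^2}$.
\end{proof}

\section{Estimate of the fluctuation and proof of Theorem \ref{thm:main}}\label{sec:main}
In this section all constants depend only on $d$.

\subsection{Two consequences of the displacement inequality}
The first is our form of $2\chi\le\xi$.

\begin{lemma}\label{lem:chixi}
Let $\theta\in\Theta$, $\bar y\in\RR^{d-1}$ and $\rho=\max\{|y-\bar y|:(n,y)\in\mathcal A_0\}$. For $p\ge2$,
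\[
\norm{H_n-\EE H_n}_p^2\le Cp\big(p+\norm{\rho}_p\big).
\]
\end{lemma}
\begin{proof}
Fix a transversal unit vector $b$. Put $a_k=\max(\norm{\Delta_{kb}}_p,3p)$ and $\pi_k=\PP(\mathcal C_{kb})$. For $\varphi(s)=|s|^p$, the second difference in \eqref{eq:convex} is at most $9p^2(|\Delta_y|+3)^{p-2}$. H\"older's inequality and the bound $(a_k+3)^{p-2}\le e\,a_k^{p-2}$ give
\[
a_{k+1}^p\le a_k^p\big(1+9e\,p^2\pi_k^{2/p}a_k^{-2}\big),\qquad\text{hence}\qquad a_{k+1}^2\le a_k^2+18e\,p\,\pi_k^{2/p}.
\]
On $\mathcal C_{kb}$, either $\rho$ or its translate by $kb$ is at least $k/2$. By Markov's inequality, $\pi_k^{2/p}\le1\wedge(8\norm{\rho}_p^2/k^2)$. Summing over $k$ gives $\sup_ka_k^2\le Cp(p+\norm{\rho}_p)$.

The shift $\tau_b$ is mixing, so $\Delta_{kb}$ converges in law to $H_n'-H_n$, where $H_n'$ is an independent copy of $H_n$. By Jensen's inequality and Fatou's lemma, $\norm{H_n-\EE H_n}_p\le\norm{H_n'-H_n}_p\le\sup_ka_k$.
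\end{proof}

\begin{lemma}\label{lem:maximal}
Let $\theta\in\Theta$, $m,N\ge0$, $\bar y\in\RR^{d-1}$ and $\delta\in(0,1]$. There is a random variable $Q\ge0$, with $\norm{Q}_p\le Cp/\delta$ for all $p\ge1$, such that
\[
\big|H_N((m,y))-H_N((m,\floor{\bar y}))\big|\le\tfrac\delta2|y-\bar y|+Q\qquad\text{for all }y\in\ZZ^{d-1}.
\]
\end{lemma}
\begin{proof}
By Theorem \ref{thm:walk}, the field $y\mapsto H_N((m,y))$ has sub-Gaussian increments for the metric $|y-y'|^{1/2}$. By Dudley's chaining bound, its oscillation over a cube of radius $r\ge1$ exceeds $s\sqrt r$ with probability at most $Ce^{-cs^2}$. Let $Q$ be the smallest nonnegative number for which the stated inequality holds. Using the cubes of radii $2^l\delta^{-2}$ around $\bar y$, we find for $t\ge1$
\[
\PP(Q>t/\delta)\le Ce^{-ct^2}+C\sum_{l\ge1}\exp\big(-c\,2^{-l}(t+2^{l-2})^2\big)\le Ce^{-ct}.\qedhere
\]
\end{proof}

\subsection{Comparison of nearby slopes}
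The transversal scale at one slope is controlled by the fluctuations at the neighboring slopes. Lemma \ref{lem:chixi} controls those in turn by the square roots of their own transversal scales. We close this loop on a grid of slopes.

\begin{prop}\label{prop:grid}
Let $n\ge2$, $k_0=\lceil2\log_2n\rceil+2$, $\delta\in(0,1]$ and $\theta,v\in\RR^{d-1}$. Suppose that for every $k\in\ZZ^{d-1}$ with $|k|\le k_0$, the slope $\theta_k=\theta+\delta k$ lies in $\Theta$ and satisfies
\begin{gather}
n\big|\Lambda(\theta_k)-\Lambda(\theta)+\delta\ip{k}{v}\big|\le2^{|k|}/\delta,\label{eq:flat}\\
\norm{H_m^{\theta_k}-m\Lambda(\theta_k)}_p\le pn^2\qquad\text{for }1\le m\le n,\ p\ge2.\label{eq:crude}
\end{gather}
Then for $1\le m\le n$ and $p\ge2$,
\[
\norm{H_m^\theta-m\Lambda(\theta)}_p\le Cp\,\delta^{-1},\qquad\norm{R_{m,n}}_p\le Cp\,\delta^{-2}.
\]
\end{prop}
By Lemma \ref{lem:apriori}, \eqref{eq:crude} holds for all large $n$ as long as the slopes $\theta_k$ stay in a fixed compact subset of $\Theta$.

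\begin{proof}
Fix $m$ and $p$. For $|k|\le k_0$ define
\[
t_k(y)=T(0,(m,y))-\ip{\theta}{y}-m\Lambda(\theta)-\delta\ip{k}{y-mv},\qquad W_k=\min_yt_k(y).
\]
Thus $W_k=H_m^{\theta_k}-m\Lambda(\theta)+m\delta\ip kv$. Put
\[
f_k=\EE W_k,\qquad s_k=\norm{W_k-f_k}_p,\qquad S=\max_{|k|\le k_0}2^{-|k|}\delta s_k,\qquad B_k=2^{|k|}(1+S)/\delta .
\]
Note that $f_k$ is concave in $k$. Write $k'\sim k$ if $|k'-k|_1=1$. For $|k|<k_0$ let
\[
\underline W_k=\min_{k'\sim k}W_{k'}=\min_y\big[t_k(y)-\delta|y-mv|\big],\qquad G_k=W_k-\underline W_k\ge0 .
\]
These definitions imply
\begin{equation}\label{eq:growth}
t_k(y)-W_k\ge\delta|y-mv|-G_k\quad\text{for all }y,\qquad\qquad\EE\underline W_k\ge\min_{k'\sim k}f_{k'}-CB_k .
\end{equation}

\noindent\textbf{Step 1: comparing the means with $\Lambda$.} Let $|k|<k_0$. Apply \eqref{eq:compose} and Lemma \ref{lem:maximal} with slope $\theta_k$ and $\bar y=mv$. For the upper bound, insert a minimizer $y$ of $t_k$, which satisfies $\delta|y-mv|\le G_k$ by \eqref{eq:growth}. We get
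\[
\underline W_k-Q\le H^{\theta_k}_{m+N}-H_N^{\theta_k}((m,\floor{mv}))-m\Lambda(\theta)+m\delta\ip kv\le W_k+\tfrac12G_k+Q .
\]
By Lemma \ref{lem:apriori}, $\EE H^{\theta_k}_{m+N}-\EE H^{\theta_k}_N$ converges to $m\Lambda(\theta_k)$ in the Ces\`aro sense as $N\to\infty$. Taking expectations and using \eqref{eq:flat} and \eqref{eq:growth}, we obtain
\begin{equation}\label{eq:means}
\min_{k'\sim k}f_{k'}\le CB_k,\qquad\qquad\tfrac32f_k-\tfrac12\min_{k'\sim k}f_{k'}\ge-CB_k .
\end{equation}

\noindent\textbf{Step 2: bounding the means.} Let $F=\max_{|k|\le k_0}2^{-|k|}\delta(-f_k)_+$. For $|k|=k_0$ the term in this maximum is bounded by a constant, by \eqref{eq:flat} and \eqref{eq:crude}. For $|k|<k_0$, the second inequality in \eqref{eq:means} reads $-f_k\le\frac13\max_{k'\sim k}(-f_{k'})+CB_k$. Hence $F\le\frac23F+C(1+S)$, that is,
\begin{equation}\label{eq:flower}
f_k\ge-CB_k,\qquad|k|\le k_0 .
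\end{equation}
Now let $|k|\le k_0-2$, and use \eqref{eq:means} to choose $k'\sim k$ with $f_{k'}\le CB_k$. By concavity and \eqref{eq:flower},
\begin{equation}\label{eq:fupper}
f_k\le2f_{k'}-f_{2k'-k}\le CB_k .
\end{equation}

\noindent\textbf{Step 3: closing the loop.} Let $|k|\le k_0-2$. By \eqref{eq:flower}, \eqref{eq:fupper} and the definition of $S$, we have $\norm{G_k}_p\le CB_k$. By \eqref{eq:growth}, every nearly optimal endpoint $(m,y)$ for $H_m^{\theta_k}$ satisfies $|y-mv|\le(G_k+3)/\delta$. Lemma \ref{lem:chixi} now gives
\[
(\delta s_k)^2\le Cp\big(p+2^{|k|}(1+S)\big).
\]
For $|k|\ge k_0-1$, \eqref{eq:crude} gives $2^{-|k|}\delta s_k\le p$. Altogether $S^2\le Cp(p+S)$, and therefore $S\le Cp$. Taking $k=0$, we conclude that $\norm{W_0}_p+\norm{G_0}_p\le Cp/\delta$. This contains the first assertion.

\medskip
\noindent\textbf{Step 4: the geodesics.} If $(m,y)$ lies on a geodesic for $H_n^\theta$, then $y$ attains the minimum in \eqref{eq:compose} with $N=n-m$. Compare it with a minimizer $y^*$ of $t_0$. By \eqref{eq:growth} and Lemma \ref{lem:maximal},
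\[
\delta|y-mv|-G_0\le t_0(y)-t_0(y^*)\le H_N((m,y^*))-H_N((m,y))\le\tfrac\delta2|y-mv|+\tfrac12G_0+2Q .
\]
So $\delta R_{m,n}\le3G_0+4Q$, which gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For small $\eta$ we have $|\Lambda(\theta+\eta)-\Lambda(\theta)+\ip{\eta}{v}|\le\frac\kappa2|\eta|^2$. Take $\delta=(\kappa n)^{-1/3}$, so that $\delta k_0\to0$. For large $n$, the left side of \eqref{eq:flat} is at most $|k|^2/(2\delta)\le2^{|k|}/\delta$. The theorem follows from Proposition \ref{prop:grid}.
\end{proof}

\section{Proof of Theorem \ref{thm:p2p} via steering}\label{sec:p2p}
Define the excess
\[
\mathsf e\big(x,x+(m,y)\big)=T\big(x,x+(m,y)\big)-m\Lambda(\theta)-\ip{\theta}{y}.
\]
It satisfies the triangle inequality. Since $v$ is the minimizer in \eqref{eq:H}, we have $T(0,z_n)-g(z_n)=\mathsf e(0,z_n)+O(1)$. The lower bound $\mathsf e(0,z_n)\ge H^\theta_n-n\Lambda(\theta)$ is handled by Theorem \ref{thm:main}. For the upper bound we concatenate point-to-plane geodesics, and adjust their slopes to aim at $z_n$.

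Let $\Sigma=-\nabla^2\Lambda(\theta)$. Fix a large $B$ and a small $\ep$, both depending on $\Sigma$. For $n^{1/4}\le m\le n$, put
\[
\delta_m=\ep\,m^{-1/3}\log n,\qquad\mathcal G_m=\big\{\eta\in\delta_m\ZZ^{d-1}:|\eta|\le Bm^{-1/3}\log n\big\}.
\]
By concavity and the Taylor expansion at $\theta$, the supergradients of $\Lambda$ at a nearby point $\theta'$ are within $C|\theta'-\theta|$ of $-v$. Hence for $\eta\in\mathcal G_m$ and large $n$, Proposition \ref{prop:grid} applies with $m$ in place of $n$, slope $\theta+\eta$, velocity $v$ and $\delta=c\,m^{-1/3}(\log n)^{-1/2}$. We use it with a moment of order $\log n$ and take a union bound. For any fixed $p$, outside an event of probability $n^{-p}$,
\[
\big|H_m^{\theta+\eta}(x)-m\Lambda(\theta+\eta)\big|\le Cm^{1/3}(\log n)^{3/2}
\]
for all such $m$ and $\eta$ and all $|x|\le n^2$. On this good event, uniformly in $m,\eta,x$,
\begin{equation}\label{eq:expansion}
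H_m^{\theta+\eta}(x)=m\Lambda(\theta)-m\ip{\eta}{v}-\tfrac m2\ip{\eta}{\Sigma\eta}+o\big(m^{1/3}\log^2n\big).
\end{equation}

Let $\eta$ and its grid neighbors belong to $\mathcal G_m$, and let $y$ attain $H_m^{\theta+\eta}(x)$. For each transversal unit vector $b$,
\[
H_m^{\theta+\eta+\delta_mb}(x)\le H_m^{\theta+\eta}(x)-\delta_m\ip by .
\]
Combining this with \eqref{eq:expansion}, we find for large $n$
\[
|y-mv-m\Sigma\eta|\le C(\Sigma)\,\ep\,m^{2/3}\log n,\qquad\mathsf e\big(x,x+(m,y)\big)\le Cm^{1/3}\log^2n .
\]
Given $r\in\RR^{d-1}$ with $|r|\le3m^{2/3}\log n$, choose $\eta$ to be a grid point closest to $\Sigma^{-1}r/m$. If $B$ is large and $\ep$ is small, the resulting $y$ satisfies
\begin{equation}\label{eq:steer}
|y-mv-r|\le m^{2/3}\log n,\qquad\mathsf e\big(x,x+(m,y)\big)\le Cm^{1/3}\log^2n .
\end{equation}

Suppose that we stand at a point $x$ with $z_n-x=(M,Mv+r)$ and $|r|\le M^{2/3}\log n$. This holds at $x=0$ with $M=n$. Applying \eqref{eq:steer} with $m=\floor{M/2}$ brings us to a point with the same property, with $M$ replaced by $M-m$. We repeat this until $M\le3n^{1/4}$, and then walk to $z_n$ along a shortest lattice path, with excess $O(n^{1/4})$. Summing the geometric series gives $\mathsf e(0,z_n)\le Cn^{1/3}\log^2n$ on the good event. On its complement we use $\mathsf e(0,z_n)\le Cn$. \qed

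\section{Regularity of the limit shape}\label{sec:shape}
If $\Lambda$ is too close to an affine function, Proposition \ref{prop:grid} makes the variance small and also confines the geodesics to a thin tube. By the argument of Wehr--Aizenman \cite{WA90} and Newman--Piza \cite{NP95}, these two conclusions are incompatible.

\begin{prop}\label{prop:notflat}
Assume the hypotheses of Theorem \ref{thm:shape}. Let $\Theta'\subset\Theta$ be compact and $\ep>0$. For all small $r$, there is no cube of radius $r$ in $\Theta'$ on which $\Lambda$ is within $r^{2d-1+\ep}$ of an affine function.
\end{prop}
\begin{proof}
Suppose that there is such a cube, with center $\theta$, and let $-v$ be the gradient of the affine function. Set $n=\floor{r^{-2d-\ep}/2}$ and $\delta=r/k_0$. The left side of \eqref{eq:flat} is at most $1/r\le1/\delta$, so Proposition \ref{prop:grid} applies. It gives $\var\,H_n\le C\delta^{-2}$. Taking $p=3\log n$, it also shows that with probability at least $1-n^{-2}$, all geodesics stay between levels $1$ and $n$ in the tube
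\[
\mathcal T=\{(m,y):1\le m\le n,\ |y-mv|\le L\},\qquad L=C\delta^{-2}\log n .
\]

By our hypothesis, we can choose $t'<t$ with $\PP(\omega\le t')>0$ and $\PP(\omega<t)<p_c$. The weights $\idc_{\{\omega\ge t\}}$ define a standard FPP model, so they satisfy Condition \ref{cond:1}. By a union bound over the endpoints, with probability tending to one, every path in $\mathcal T$ from level $1$ to level $n$ has at least $cn$ edges of weight at least $t$. Let $q_e$ be the probability that $\omega_e\ge t$ and that $e$ lies on a self-avoiding geodesic. We have shown that $\sum_{e\subset\mathcal T}q_e\ge cn$.

As a function of $\omega_e$, the variable $H_n$ is the minimum of a constant and a linear function of slope one. On the event defining $q_e$, it has slope one throughout $[t',t]$. So the nondecreasing function $\phi_e(s)=\EE[H_n\mid\omega_e=s]$ satisfies $\phi_e(t)-\phi_e(t')\ge(t-t')q_e$, and $\var\,\phi_e(\omega_e)\ge cq_e^2$. The inequalities of Bessel and Cauchy--Schwarz give
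\[
C\delta^{-2}\ge\var\,H_n\ge\sum_{e\subset\mathcal T}\var\,\phi_e(\omega_e)\ge\frac{cn^2}{nL^{d-1}} .
\]
Thus $n\le r^{-2d}(\log n)^C$. For small $r$ this contradicts the choice of $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
Suppose that the limit shape has a corner. By lattice symmetry, we may assume that it lies in a direction $(1,v)$. Then the subdifferential of $g(1,\cdot)$ at $v$ has nonempty interior. This interior is contained in $\Theta$, and on it $\Lambda(\theta)=g(1,v)-\ip{\theta}{v}$ is affine. This contradicts Proposition \ref{prop:notflat}.

Let $d=2$. We now know that $g$ is differentiable away from $0$, so $\theta(v)=\partial_vg(1,v)$ is continuous. By symmetry, $\theta(1)=g(1,1)/2$. This is strictly less than $g(0,1)$, since otherwise the limit shape would be an $\ell^1$ ball. Hence $\theta(v)$ stays in a compact subset of $\Theta$ for $v$ in a neighborhood of $[-1,1]$.

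Take nearby points $v_1<v_2$ in this neighborhood, and put $2r=\theta(v_2)-\theta(v_1)$. On $[\theta(v_1),\theta(v_2)]$ the slopes of $\Lambda$ lie in $[-v_2,-v_1]$, so $\Lambda$ is within $r(v_2-v_1)$ of an affine function there. Proposition \ref{prop:notflat} gives $v_2-v_1\ge r^{2+\ep}$. Thus $\theta(v)$ is H\"older continuous with exponent $1/(2+\ep)$. The remaining directions follow by symmetry.
\end{proof}

\appendix

\section{The vertex model as a first passage percolation}\label{app:vertex}
In Definition \ref{def:vertex}, the inputs of the vertex $(x,y)$ are $i_1=h(x,y-1)-h(x-1,y-1)$ and $j_1=I-h(x-1,y)+h(x-1,y-1)$. So the update rule reads
\[
h(x,y)=\max\big(h(x-1,y),\ h(x,y-1),\ h(x-1,y-1)+w_{x,y}\big),\qquad h(x,0)=h(0,y)=0,
\]
and the increments of $h$ in both directions lie in $[0,I]$.

\begin{proof}[Proof of Corollary \ref{cor:vertex}]
Extend $w$ to an i.i.d.\ field on $\ZZ^2$, and take $\mathcal S=\{\pm e_1,\pm e_2,e_1+e_2\}$. Give weight $1/2$ to the nearest neighbor edges, and weight $1-w_{x,y}/(2I)$ to the diagonal edge entering $(x,y)$. We claim that
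\[
T(0,(x,y))=\frac{|x|+|y|}2-\frac{h(x_+,y_+)}{2I}.
\]
Along each edge, the right side increases by at most the weight of that edge, so it is a lower bound for $T$. In the positive quadrant it is attained by following the recursion for $h$. Elsewhere it is attained by a nearest neighbor path.

All weights are at least $1/2$. So the function $g$ given by subadditivity is positive away from $0$, and $\EE T(0,z)\ge g(z)$. The height $h(x,y)$ depends on $x$ independent columns of $w$, and changing one column changes it by at most $I$. McDiarmid's inequality therefore verifies Condition \ref{cond:1}. Here $\Theta=(-\frac12,\frac12)$, and with $\varrho=I(1-2\theta)$,
\[
H_n^\theta=\frac n2-\frac1{2I}\max_{y\ge0}\big(h(n,y)-\varrho y\big).
\]
The corollary now follows from Theorem \ref{thm:main}.
\end{proof}

\section{Unbounded weights}\label{app:unbounded}
We use two known estimates.
\begin{itemize}
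\item \cite[Proposition 5.8]{Kes86}: In standard FPP, the probability that some self-avoiding path from $0$ with at least $N$ edges has weight less than $cN$ is at most $Ce^{-cN}$.
\item \cite{Mar02}: For i.i.d.\ nonnegative site variables $X_x$, the expected maximum of $\sum_{x\in A}X_x$ over connected sets $A\ni0$ of size $N$ is at most $CN\int_0^\infty\PP(X_0>s)^{1/d}ds$.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{cor:unbounded}]
A superscript $K$ refers to the truncated weights $\omega\wedge K$, with $K\ge1$. By the first estimate applied to $\omega\wedge1$, with probability tending to one as $|z|\to\infty$, a self-avoiding optimal path for $T^K(0,z)$ has at most $C|z|$ edges, where $C$ does not depend on $K$. Apply the second estimate to $X_x=\sum_i(\omega_{(x,x+e_i)}-K)_+$. This gives
\[
0\le g(z)-g^K(z)\le Ce^{-cK}|z| .
\]
Fix a compact set $\Theta'\subset\Theta$. It follows that for some $K_0$ and all $K\ge K_0$, we have $\Theta'\subset\Theta^K$ and $|\Lambda-\Lambda^K|\le Ce^{-cK}$ on $\Theta'$.

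Take $K=A\log n$ with $A$ large, so that $|\Lambda-\Lambda^K|\le n^{-2}$. We apply Proposition \ref{prop:grid} to the weights $(\omega\wedge K)/K$, with slope $\theta/K$ and mesh $\delta/K$. The bound \eqref{eq:crude} holds for large $n$, because $H_m^{K_0}\le H_m^K\le mK$. In the original units, the proposition says the following. If the slopes $\theta_k$ lie in $\Theta'$ and
\[
n\big|\Lambda^K(\theta_k)-\Lambda^K(\theta)+\delta\ip kv\big|\le2^{|k|}K^2/\delta,\qquad|k|\le k_0,
\]
then
\begin{equation}\label{eq:truncated}
\norm{H_n^K-n\Lambda^K(\theta)}_p\le CpK^2\delta^{-1},\qquad\norm{R^K_{m,n}}_p\le CpK^2\delta^{-2}.
\end{equation}

If $\Lambda$ is twice differentiable at $\theta$, we may take $\delta=c(K^2/n)^{1/3}$, and we obtain $\var\,H_n^K\le CK^{8/3}n^{2/3}$. By the bounds of Section \ref{sec:prelim} for $\omega\wedge K_0$, the geodesics for $H_n^K$ stay within distance $n^2$ of the origin, except with probability $Ce^{-cn}$. For large $A$, all weights in this region are below $K$, except with probability $n^{-10}$. When both events occur, $H_n=H_n^K$. Since $\norm{H_n}_4+\norm{H_n^K}_4\le CnK$, we get $\norm{H_n-H^K_n}_2\le1$ for large $n$. This proves the variance bound.

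For the limit shape, we run the proof of Proposition \ref{prop:notflat} in the truncated model, using \eqref{eq:truncated}. The lower bound on the variance involves only the thresholds $t'<t<K$, so its constants do not depend on $K$. The powers of $K$ in \eqref{eq:truncated} are absorbed by the factor $(\log n)^C$. Hence Proposition \ref{prop:notflat} holds, and Theorem \ref{thm:shape} follows from it as before.
\end{proof}

\end{document}
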